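# Diffusion approximation in averaging and Dynkin games with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We couple the slow motion of a smooth, rapidly mixing fast–slow system with its limiting diffusion so that their uniform distance is $O(\varepsilon^{1-\delta})$, for every $\delta>0$ and in every $L^p$. The dimension is arbitrary, the noise need not have product form, and the diffusion may be degenerate. The main step is a Komlós–Major–Tusnády (KMT) theorem for mixing sequences together with their iterated sums. We also prove that $N$-step schemes with independent noise approximate the values of Dynkin games with path-dependent Lipschitz payoffs within $O(N^{-1/2+\delta})$. Both exponents are optimal.

## 1. Introduction

### 1.1 Setting

Call a stationary sequence $(\xi_k)_{k\in\mathbb Z}$ in a normed space *rapidly mixing* if for every $q$ there is $M_q$ such that

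$$
\big|EH(\xi_{i_1},\dots,\xi_{i_n})-EH(\xi_{i_1},\dots,\xi_{i_j},\xi'_{i_{j+1}},\dots,\xi'_{i_n})\big|\le M_q\,n\,(i_{j+1}-i_j)^{-q}.\tag{M}
$$

Here $i_1<\dots<i_n$, $1\le j<n$, $\xi'$ is an independent copy of $\xi$, and $H$ is any measurable function that is bounded by $1$ and $1$-Lipschitz in each variable.

This is Leppänen's functional correlation bound [Le] with a superpolynomial rate. It holds whenever the $\beta$-mixing or $\phi$-mixing coefficients decay faster than every power. By [F], it also holds for Hölder observables of mixing maps modelled by Young towers with superpolynomial tails, such as Anosov diffeomorphisms and the Sinai billiard map.

Let $(B_k,b_k)$ be a stationary sequence of random vector fields on $\mathbb R^d$, rapidly mixing for the supremum norm. Assume that $EB_k\equiv0$ and that $\|B_k\|_{C^s}+\|b_k\|_{C^s}\le L_s$ for every $s$, with deterministic $L_s$. The slow motion is any sequence satisfying

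$$
X_k=X_{k-1}+\varepsilon B_k(X_{k-1})+\varepsilon^2b_k(X_{k-1})+r_k,\qquad X_0=x_0,\quad |r_k|\le L_0\varepsilon^3.\tag{1.1}
$$

Put $X^\varepsilon(t)=X_{\lfloor t/\varepsilon^2\rfloor}$.

This includes Khasminskii's equation [Kh]
$$\dot x=\varepsilon^{-1}B(x,\xi(t/\varepsilon^2))+b(x,\xi(t/\varepsilon^2)).$$
Indeed, its solution moves by $O(\varepsilon)$ between the times $k\varepsilon^2$. At these times Taylor's formula gives (1.1) with

$$
B_k=\int_{k-1}^kB(\cdot,\xi(s))\,ds,\qquad b_k=\int_{k-1}^k\Big(b(\cdot,\xi(s))+DB(\cdot,\xi(s))\int_{k-1}^sB(\cdot,\xi(u))\,du\Big)ds .
$$

The limiting diffusion solves $d\Xi=\sqrt A(\Xi)\,dW+c(\Xi)\,dt$, $\Xi(0)=x_0$, where

$$
A(x)=\sum_{k\in\mathbb Z}E[B_0(x)\otimes B_k(x)],\qquad c(x)=Eb_0(x)+\sum_{k\ge1}E[DB_k(x)B_0(x)].
$$

### 1.2 Results

**Theorem 1.** *Let $T,\delta,Q>0$ and $p\ge1$. There is $C$, independent of $x_0$, such that for every $\varepsilon\in(0,1]$ the processes $X^\varepsilon$ and $\Xi$ can be coupled with*

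$$
P\Big(\sup_{t\le T}|X^\varepsilon(t)-\Xi(t)|>\varepsilon^{1-\delta}\Big)\le C\varepsilon^Q,\qquad \Big\|\sup_{t\le T}|X^\varepsilon(t)-\Xi(t)|\Big\|_p\le C\varepsilon^{1-\delta}.
$$

For a sequence $y$ of vectors write $S_{kl}(y)=\sum_{k<i\le l}y_i$ and $\mathbb S_{kl}(y)=\sum_{k<i<j\le l}y_i\otimes y_j$.

**Theorem 2.** *There is an absolute constant $K$ with the following property. Let $\gamma\in(0,1)$ and $Q>0$. Let $(\xi_k)$ be centered and rapidly mixing in Euclidean $\mathbb R^m$, with $|\xi_k|\le L$ and $m\le N^\gamma$. Put*
$$\Sigma=\sum_{k\in\mathbb Z}E\,\xi_0\otimes\xi_k,\qquad \Gamma=\sum_{k\ge1}E\,\xi_0\otimes\xi_k.$$
*Then $\xi$ can be coupled with i.i.d. $\mathcal N(0,\Sigma)$ vectors $g_1,\dots,g_N$ so that, with probability at least $1-CN^{-Q}$, for all $0\le k<l\le N$,*

$$
|S_{kl}(\xi)-S_{kl}(g)|\le N^{K\gamma},\qquad |\mathbb S_{kl}(\xi)-\mathbb S_{kl}(g)-(l-k)\Gamma|\le N^{K\gamma}\sqrt{l-k}.
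$$

*The constant $C$ depends only on $\gamma,Q,L$ and $(M_q)$. In particular, $\Sigma$ may be singular or nearly singular.*

For games, let $F_t\le G_t$ be functionals of a path $\upsilon$. As in [K1], assume that $F$, and likewise $G$, satisfies for $s\le t$

$$
|F_t(\upsilon)-F_t(\upsilon')|\le L\sup_{[0,t]}|\upsilon-\upsilon'|,\qquad
|F_t(\upsilon)-F_s(\upsilon)|\le L(t-s)\big(1+\sup_{[s,t]}|\upsilon|\big)+L\sup_{[s,t]}|\upsilon-\upsilon_s|.
$$

We also allow $G\equiv+\infty$, which is optimal stopping. Put $\mathcal R(s,t)=G_s1_{s<t}+F_t1_{t\le s}$. Let
$$V^\Xi=\inf_\sigma\sup_\tau E\,\mathcal R(\sigma,\tau)(\Xi),$$
over stopping times of $W$ in $[0,T]$. Let $V^\varepsilon$ be the corresponding value for $X^\varepsilon$, over stopping times of the noise with values in $\varepsilon^2\mathbb Z\cap[0,T]$.

**Theorem 3.** *Suppose the $(B_k,b_k)$ are i.i.d., $r_k=0$, and $N=T/\varepsilon^2$ is an integer. Then $|V^\varepsilon-V^\Xi|\le C_\delta N^{-1/2+\delta}$ for every $\delta>0$.*

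**Optimality.** Take $d=T=1$, $x_0=0$, $b_k=0$ and $B_k\equiv\xi_k$, with $\xi_k$ bounded, i.i.d., centered, of variance one and with $E\xi_0^3\ne0$. Expanding the characteristic function gives
$$E\sin X_N-E\sin\Xi(1)=-\tfrac16e^{-1/2}E\xi_0^3\,\varepsilon+O(\varepsilon^2).$$
So no coupling has $L^1$ error $o(\varepsilon)$. These two expectations are also the game values for $F_t=\sin\upsilon_t-(1-t)$ and $G_t=\sin\upsilon_t+(1-t)$, since neither player gains by stopping early. Thus the exponents in Theorems 1 and 3 cannot be improved.

### 1.3 Previous results

*Diffusion approximation.* Kifer [K1] proved $E\sup|X^\varepsilon-\Xi|^{2M}\le C\varepsilon^{1/(500d)}$ under $\phi$-mixing, and treated dynamical fast motions in [K2]. Friz and Kifer [FK] obtained almost sure approximations of iterated sums, and of slow motions with product noise $\sigma(x)\xi$, with an unspecified positive exponent.

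For a scalar slow variable and uniformly hyperbolic fast dynamics, Antoniou and Melbourne [AM] obtained the Prokhorov rate $\varepsilon^{1/3-\delta}$; see [LW] for Wasserstein rates. Konakov, Kucher and Mammen [KKM] couple uniformly elliptic Markov chains having smooth densities with diffusions. Their bounds do not go below $N^{-1/6}$.

*Sums.* Under (M), the best Wasserstein rate in the invariance principle was $N^{-1/4+\delta}$. Fleming-Vázquez and Wang [FW] record beating $N^{-1/4}$ as an open problem for dynamical systems, even in the stationary case. Theorem 1, with $B_k$ constant in space, solves it for rapidly mixing systems.

KMT-type rates for sums were known for independent variables [KMT, Z], functions of i.i.d. sequences [BLW, KW], and processes with Markov structure, as in [CDKM]. Those results do not control iterated sums. Under mixing or spectral assumptions alone, the best coupling error for sums that I know of is $N^{1/4+\delta}$ [Go, Ha].

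*Games.* For path-dependent Lipschitz payoffs, Kifer obtained $N^{-1/4}(\log N)^{3/4}$ in the one-dimensional Black–Scholes model [K3] and $\varepsilon^{1/(1000d)}$ in general [K1]. See [BDG] for the Skorokhod embedding approach to scalar diffusions.

We require more smoothness and a faster mixing rate than [K1]. Theorem 3 is restricted to independent noise, the case relevant for computation. We do not prove that $N^\delta$ can be replaced by a logarithm.

### 1.4 Method and conventions

We interpolate between the data and Gaussian noise, and construct an explicit velocity field that transports the interpolating laws. In the Haar basis, a cumulant term on a dyadic interval $I$ has size $|I|$. Two Gaussian integrations by parts gain $|I|^{-1}$. Each Haar coefficient therefore has to move only a little.

The dyadic viewpoint comes from [KMT], and bounding transport distances by a velocity field from [OV, Bo]. Lemma 2.2 is a cumulant expansion of the kind used in [EKS]. Lemma 4.1 adapts Davie's discrete method [Da]. The use of rough paths in averaging follows [KM, FK].

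Throughout, $\gamma$ and a large $Q$ are fixed, $N$ is large, and
$$\nu=N^\gamma.$$
Constants $C$ may depend on the hypotheses and on fixed parameters such as $\gamma,Q,p,q,R$. They never depend on $N,m,\Sigma$ or time indices. The letter $K$ denotes *absolute* constants, and "w.h.p." means outside an event of probability at most $CN^{-Q}$.

We write $Y\prec a$ if $\|Y\|_p\le C_p\nu^Ka$ for all $p$. This implies $|Y|\le\nu^{K+1}a$ w.h.p. The relation $\prec$ is preserved by maxima over polynomially many variables. Other notation is local to each section.

## 2. Cumulants

Let $\xi$ be as in Theorem 2. Choose coordinates with $\Sigma=\operatorname{diag}(\sigma_a^2)$ and put $\bar\sigma_a=\max(\sigma_a,N^{-1/2})$. For $\mathbf a=(a_1,\dots,a_r)$ with $r\ge2$, define the total cumulant
$$\kappa^{\mathbf a}=\sum_{i_2,\dots,i_r\in\mathbb Z}\kappa(\xi_0^{a_1},\xi_{i_2}^{a_2},\dots,\xi_{i_r}^{a_r}).$$
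It is symmetric in $\mathbf a$, and $\kappa^{ab}=\Sigma^{ab}$.

**Lemma 2.1.** (a) *For every $q$,*
$$|\kappa(\xi_{i_1}^{a_1},\dots,\xi_{i_r}^{a_r})|\le C(1+\operatorname{diam}\{i_s\})^{-q}.$$
*Consequently, for every integer interval $\mathcal K$ and all real $c_i$,*
$$\Big\|\sum_{i\in\mathcal K}c_i\xi_i^a\Big\|_p\le C|\mathcal K|^{1/2}\max|c_i|.\tag{2.1}$$

(b) $|\kappa^{\mathbf a}|\le C\nu\,\bar\sigma_{\min}\bar\sigma_{\max}$, *where the extremes are taken over $a_1,\dots,a_r$.*

*Proof.* (a) Split the indices at their largest gap. The cumulant is a polynomial in moments, and it vanishes if the two groups are independent. Apply (M) to each moment. All cumulants of the centered sum in (2.1) are then $O(|\mathcal K|)$ when $\max|c_i|\le1$, which gives (2.1).

(b) Assume that $a_1$ attains the minimum. Put $\alpha=\gamma/r$ and $h=\lceil N^\alpha\bar\sigma_{\max}^{-2}\rceil$, so that $N^\alpha/C\le h\le2N^2$. Let
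$$T_2=\sum_{0<i\le h}\xi_i^{a_2},\qquad T_s=\sum_{-h<i\le2h}\xi_i^{a_s}\quad(3\le s\le r).$$
By (a), each $T=T_s$ satisfies $ET^2\le3h\sigma_{a_s}^2+C\le CN^\alpha$ and $|\kappa_p(T)|\le Ch$.

For even $p\ge4$, the difference $ET^p-\kappa_p(T)$ is a linear combination of products of at least two moments, each of order at least two. By log-convexity of moments, each product is at most $\|T\|_2^2\|T\|_p^{p-2}$ in absolute value. Hence, for large $p$,
$$\|T\|_p\le C(\|T\|_2+h^{1/p})\le CN^\alpha.$$

The moment–cumulant formula gives a centered polynomial $\Pi$ in $T_2,\dots,T_r$ such that $\kappa(Y,T_2,\dots,T_r)=E[Y\Pi]$ for all $Y$. By Hölder's inequality, $\|\Pi\|_2\le CN^{\alpha r}=C\nu$. By (a),
$$\sum_{i\in\mathbb Z}E[\xi_i^{a_1}\Pi]=h\kappa^{\mathbf a}+O(N^{-1}).$$

Let $\Pi_k$ be the shifts of $\Pi$. Cauchy–Schwarz for $|k|\le4h$ and (M) for $|k|>4h$ give $\sum_k|E\Pi_0\Pi_k|\le Ch\nu^2$. The long-run covariance matrix of $(\xi_k^{a_1},\Pi_k)$ is positive semidefinite, so
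$$\Big|\sum_iE[\xi_i^{a_1}\Pi]\Big|\le C\sigma_{a_1}h^{1/2}\nu.$$
Divide by $h$, and use $h^{-1/2}\le\bar\sigma_{\max}$ and $N^{-1}\le\bar\sigma_{\min}\bar\sigma_{\max}$. ∎

From now on $\xi=(\xi_1,\dots,\xi_N)$ and $\ell=\lceil\nu\rceil$. For a label $\alpha=(j,b)$ write $\xi_\alpha=\xi_j^b$ and $\partial_\alpha=\partial_j^b$.

**Lemma 2.2.** *Suppose that, for $0\le k\le R+1$, the partial derivatives of order $k$ of $\phi:(\mathbb R^m)^N\to\mathbb R$ are bounded by $C\nu^{-3k}$. Then*

$$
E[\xi_i^a\phi(\xi)]=\sum_{r=1}^R\frac1{r!}\sum_{\alpha_1,\dots,\alpha_r}\kappa(\xi_i^a,\xi_{\alpha_1},\dots,\xi_{\alpha_r})\,E\,\partial_{\alpha_1}\cdots\partial_{\alpha_r}\phi(\xi)+O(\nu^{-R}),
$$

*where the labels $(j,b)$ range over $1\le j\le N$, $|j-i|\le\ell$.*

*Proof.* There are at most $C\nu^2$ labels. Let $\xi^\circ$ be $\xi$ with the corresponding entries set to zero. Replacing $\phi(\xi)$ by its Taylor polynomial of degree $R$ at $\xi^\circ$ costs $O(\nu^{-R})$.

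Consider one Taylor term, with $H=\partial_{\alpha_1}\cdots\partial_{\alpha_k}\phi(\xi^\circ)$. The moment–cumulant recursion gives

$$
E\Big[\xi_i^aH\prod_{s\le k}\xi_{\alpha_s}\Big]=\sum_{S\subset[k]}\kappa(\xi_i^a,\xi_{\alpha_S})\,E\Big[H\prod_{s\notin S}\xi_{\alpha_s}\Big]+\sum_{S\subset[k]}\kappa(\xi_i^a,\xi_{\alpha_S},H)\,E\prod_{s\notin S}\xi_{\alpha_s}.
$$

The distances of the $k$ labels from $i$ leave a gap of length at least $\ell/(R+1)$ in $[0,\ell]$. This gap separates an inner group of variables, containing $\xi_i^a$, from an outer group, containing $H$.

Apply (M) twice to make the left, inner and right parts independent, and once more to rejoin the left and right parts. This decouples the inner group from the outer group at a cost $O(N\ell^{-q})$ in each moment. The cumulants containing $H$ are therefore $O(N\ell^{-q})$. For large $q$ their total contribution is $O(\nu^{-R})$.

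Group the remaining terms by $r=|S|$. We obtain the stated formula with each $r$-th derivative replaced by its Taylor polynomial of degree $R-r$ at $\xi^\circ$. Undoing these replacements costs $O(\nu^{-R})$. ∎

## 3. Proof of Theorem 2

We may assume $N=2^n$. Fix $R$ so large that $Nm\nu^{-R}\le N^{-Q}$.

### 3.1 Gaussian smoothing at all scales

For a dyadic interval $I\subset\{1,\dots,N\}$ with $|I|\ge2$, let $h_I$ equal $1$ on its left half, $-1$ on its right half, and $0$ elsewhere. Add one index $*$, with $h_*=1$ on $\{1,\dots,N\}$ and $|*|=N$. We regard $*$ as a further copy of $\{1,\dots,N\}$ that strictly contains all the intervals.

The $h_I$ form an orthogonal basis with $n+1$ levels. Put
$$\Lambda_I(j)=|I|^{-1}\sum_{i\le j}h_I(i)\in[0,1],\qquad 0\le j\le N.$$
This function vanishes outside $I$.

Take $\xi$, i.i.d. $g_i\sim\mathcal N(0,\Sigma)$ and i.i.d. $Z_I\sim\mathcal N(0,\mathrm{Id}_m)$, all independent. For $0\le t\le1$ set

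$$
\lambda=\nu^4,\qquad z_i=\sum_I\frac{h_I(i)}{|I|}Z_I,\qquad w=w^t=\sqrt t\,g+\lambda z,\qquad y^t=\sqrt{1-t}\,\xi+w^t.
$$

The covariance of $w$ is invertible and has norm at most $C\lambda^2$. The Haar coefficients $w_I^a=\sum_ih_I(i)w_i^a$ are independent, with variances
$$(s_I^a)^2=t|I|\sigma_a^2+\lambda^2\ge\max(\lambda^2,\,t|I|\bar\sigma_a^2).\tag{3.1}$$

Let $\zeta=\operatorname{Cov}(w)^{-1}w$. In Haar coordinates,

$$
\zeta_i=\sum_Ih_I(i)\zeta_I,\qquad \zeta_I^a=\frac1{|I|}\sum_ih_I(i)\zeta_i^a=\frac{w_I^a}{(s_I^a)^2}.
$$

Thus $\|\zeta_I^a\|_2=1/s_I^a$ and $\|\zeta_i^a\|_2\le C\nu^{-3}$. Also $E\zeta_i^aw_j^b=\delta_{ij}\delta_{ab}$.

We use the following standard facts about polynomials $P,u_i$ in $\zeta$ of degree at most $R+2$; see [J]. Colons denote Wick products.

* **(G1)** $\|P\|_p\le C\|P\|_2$. For linear forms $\eta_s$, $\|{:}\eta_1\cdots\eta_r{:}\|_2\le C\prod\|\eta_s\|_2$.
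* **(G2)** $P(\partial_x)Ef(x+w)=E[f(x+w)\,{:}P(\zeta){:}]$ for polynomially bounded $f$.
* **(G3)** $\|\partial P/\partial\zeta_J^b\|_2\le Cs_J^b\|P\|_2$.
* **(G4)** $\big\|\sum_i(u_iw_i^b-\partial u_i/\partial\zeta_i^b)\big\|_2^2\le C\lambda^2\sum_i\|u_i\|_2^2$.

Fact (G4) is the $L^2$ bound for the Skorokhod integral on finitely many Wiener chaoses.

Set $\partial_j=0$ for $j\notin[1,N]$ and $\nabla_j=\partial_j-\partial_{j+1}$. A *velocity* $V=(V_0,\dots,V_N)$ acts as the operator $\sum_jV_j\cdot\nabla_j$. Equivalently, it moves the increments by $\dot y_i=V_i-V_{i-1}$.

Call $V$ *admissible of size $\mu$* if
$$V_j=V_j^{\rm loc}+\sum_I\Lambda_I(j)v_I,$$
where:

1. $V_j^{\rm loc}$ and $v_I$ are $\mathbb R^m$-valued polynomials in $\zeta$ of degree at most $R$, and all are $\prec\mu$;
2. $V_j^{\rm loc}$ depends only on the $\zeta_i$ with $|i-j|\le2\ell$;
3. $v_I$ depends only on the $\zeta_J$ with $J\supseteq I$, and is odd in the vector $\zeta_I$ if $I\ne*$.

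### 3.2 The velocity field

**Proposition 3.1.** *For $0<t<1$ there is an admissible velocity $V$ of size $\mu(t)=\min(1/t,N)$ such that*

$$
\frac d{dt}Ef(y^t)=E\sum_jV_j\cdot\nabla_jf(y^t)+O\big(N^{-Q}(1-t)^{-1/2}\big).\tag{3.2}
$$

*This holds uniformly over locally Lipschitz $f$ with $|f|\le1$ and polynomially bounded gradient.*

*Proof.* Put $\phi_t(x)=Ef(x+w^t)$. By (G1) and (G2), its derivatives of order $k\le R+2$ are $O(\nu^{-3k})$. Define the operators

$$
\mathcal D_r=\sum_{\mathbf a}\kappa^{\mathbf a}\sum_{i=1}^N\partial_i^{a_1}\cdots\partial_i^{a_r},
$$
$$
\mathcal L_r=\sum_{\mathbf a}\sum_{i=1}^N\ \sum_{j_2,\dots,j_r:\,|j_s-i|\le\ell}\kappa(\xi_i^{a_1},\xi_{j_2}^{a_2},\dots,\xi_{j_r}^{a_r})\,\partial_i^{a_1}\partial_{j_2}^{a_2}\cdots\partial_{j_r}^{a_r}.
$$

We have $\partial_t\phi_t=\frac12\mathcal D_2\phi_t$. Apply Lemma 2.2 to the functions $(\partial_i^a\phi_t)(\sqrt{1-t}\,\cdot)$. Up to the error allowed in (3.2),

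$$
\frac d{dt}Ef(y^t)=E\Big[\Big(\frac12\mathcal D_2-\sum_{r=2}^{R+1}\frac{(1-t)^{r/2-1}}{2(r-1)!}\mathcal L_r\Big)\phi_t\Big](\sqrt{1-t}\,\xi).\tag{3.3}
$$

The operator in (3.3) is a linear combination, with bounded coefficients, of the $\mathcal L_r-\mathcal D_r$ for $r\ge2$ and the $\mathcal D_r$ for $r\ge3$. We write each of these as a sum of terms $\nabla_j^aP(\partial)$. By (G2), such a term contributes ${:}P(\zeta){:}$ to $V_j^a$.

*The terms $\mathcal L_r-\mathcal D_r$.* By Lemma 2.1(a), truncating the series for $\kappa^{\mathbf a}$ to $|j_s-i|\le\ell$ costs $O(N^{-Q})$ in total.

In $\mathcal L_r$, replace the factors $\partial_{j_s}$ by $\partial_i$ one at a time. Each difference $\partial_{j_s}-\partial_i$ is, up to sign, a sum of $|j_s-i|$ operators $\nabla_j$. This gives a sum $\sum_{j,a}\nabla_j^aP_j^a(\partial)$. Here $P_j^a$ is homogeneous of degree $r-1$ and involves only indices within $2\ell$ of $j$.

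By Lemma 2.1(a), for fixed $j$ the absolute values of the coefficients sum to at most $Cm^r$. The contribution to $V_j^{\rm loc}$ therefore has $L^2$ norm at most $Cm^r\nu^{-3(r-1)}\le C$.

*The terms $\mathcal D_r$ with $r\ge3$.* Put
$$\partial_I=|I|^{-1}\sum_ih_I(i)\partial_i=\sum_j\Lambda_I(j)\nabla_j,$$
so that $\partial_i=\sum_Ih_I(i)\partial_I$. Then

$$
\mathcal D_r=\sum_{\mathbf a}\sum_{I_1,\dots,I_r}\kappa^{\mathbf a}\Big(\sum_i\prod_sh_{I_s}(i)\Big)\partial_{I_1}^{a_1}\cdots\partial_{I_r}^{a_r}.
$$

The bracket is nonzero only if the $I_s$ form a chain whose smallest member $I$ either equals $*$ or occurs an even number of times. It then equals $\pm|I|$, and in both cases $I$ occurs at least twice.

Among the slots carrying $I$, choose a slot $s_0$ with the smallest $\bar\sigma_{a_s}$. Keep its derivative on $f$ and integrate the others by parts. Up to a bounded factor, the contribution to $v_I^{a_{s_0}}$ is
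$$|I|\,\kappa^{\mathbf a}\;{:}\prod_{s\ne s_0}\zeta_{I_s}^{a_s}{:}\,.\tag{3.4}$$
This has property 3.

At least two slots remain, and one of them attains $\bar\sigma_{\max}$. Use the second bound in (3.1) for that slot and for one other, and the first bound for the rest. With Lemma 2.1(b), the $L^2$ norm of (3.4) is at most

$$
C\,\frac{|I|\,\nu\bar\sigma_{\min}\bar\sigma_{\max}}{t|I|\,\bar\sigma_{\min}\bar\sigma_{\max}}\,\lambda^{3-r}=C\nu t^{-1}\lambda^{3-r}.
$$

It is also at most $CN\lambda^{3-r}$. For given $I$ there are at most $(m(n+1))^r\le C\nu^{2r}$ terms. Therefore
$$\|v_I\|_2\le C\mu(t)\sum_{r=3}^{R+1}\nu^{2r+1}\lambda^{3-r}\le C\nu^7\mu(t).$$
The exponent of $\nu$ does not depend on $R$, so (G1) completes the proof. ∎

### 3.3 Admissible velocities move the area slowly

Let $D=2\ell+1$ and $u\wedge v=u\otimes v-v\otimes u$. Define the *delayed area* and a metric on $(\mathbb R^m)^N$ by

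$$
\mathcal A_{kl}(y)=\sum_{k<i,\ i+D<j\le l}y_i\wedge y_j,
$$
$$
\rho(y,y')=\max_{k<l}\max\Big(|S_{kl}(y)-S_{kl}(y')|,\ \frac{|\mathcal A_{kl}(y)-\mathcal A_{kl}(y')|}{\sqrt{l-k}}\Big).
$$

Let $\dot{\mathcal A}_{kl}$ be the derivative of $\mathcal A_{kl}$ at $y$ along $V$. The speed of $V$ in the metric $\rho$ is
$$|V|_y=\max_{k<l}\max\big(|V_l-V_k|,\ |\dot{\mathcal A}_{kl}|/\sqrt{l-k}\big).$$

**Lemma 3.2.** *Let $V$ be admissible of size $\mu$. Let $x$ be a random sequence that is independent of $w$ and satisfies (2.1). Then $|V|_{x+sw}\prec\mu$, uniformly in $s,t\in[0,1]$.*

*Proof.* Clearly $V_j\prec\mu$. Put $y=x+sw$, so that $S_{kl}(y)\prec\sqrt{l-k}$. We may assume $l-k>D+1$, since otherwise $\mathcal A_{kl}=0$. Summing the increments of $V$ gives

$$
\dot{\mathcal A}_{kl}=\sum_{j=k+1}^{l-D-1}V_j\wedge y_{j+D+1}+\sum_{j=k+D+1}^{l-1}V_j\wedge y_{j-D}-V_k\wedge S_{k+D+1,l}(y)-V_l\wedge S_{k,l-D-1}(y).
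$$

The last two terms are $\prec\mu\sqrt{l-k}$. So are the at most $2D$ summands outside the common range $\mathcal K=[k+D+1,l-D-1]$. On $\mathcal K$, the contribution of $x$ is bounded by (2.1), conditionally on $w$. It remains to show, for all $a,b$, that
$$\sum_{j\in\mathcal K}V_j^a(w_{j-D}^b+w_{j+D+1}^b)\prec\mu\sqrt{|\mathcal K|}.$$

By (G1) and (G4), it suffices to prove this bound in $L^2$ for the trace

$$
\sum_{j\in\mathcal K}\Big(\frac{\partial}{\partial\zeta_{j-D}^b}+\frac{\partial}{\partial\zeta_{j+D+1}^b}\Big)V_j^a.
$$

Since $D>2\ell$, the part $V^{\rm loc}$ contributes nothing. Thus the trace equals

$$
\sum_I\sum_{J\supseteq I}c_{IJ}\frac{\partial v_I^a}{\partial\zeta_J^b},\qquad c_{IJ}=\frac1{|J|}\sum_{j\in\mathcal K}\Lambda_I(j)\big(h_J(j-D)+h_J(j+D+1)\big).
$$

We have $|c_{IJ}|\le2|\mathcal K\cap I|/|J|$ and $s_J^b\le C\lambda\sqrt{|J|}$. By (G3), each term is $\prec\mu\sqrt{|\mathcal K\cap I|}$. This disposes of $I=*$. For the other terms, fix the levels of $I$ and $J$; there are at most $(n+1)^2$ choices.

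*Case $J\ne I$.* The term indexed by $I$ is odd in $\zeta_I$ and involves no other $\zeta_{I'}$ of the same level. These terms are therefore orthogonal, and their sum is $\prec\mu\sqrt{|\mathcal K|}$.

*Case $J=I=(u,v]$.* Under $j\mapsto u+v-j$, the function $\Lambda_I(j)$ is even and $h_I(j-D)+h_I(j+D+1)$ is odd. Hence $c_{II}=0$ if $I\subset\mathcal K$. At most two intervals of the level meet $\mathcal K$ without being contained in it, so the same bound follows. ∎

### 3.4 The coupling

By Proposition 3.1 and Lemma 3.2, there is an absolute $K$ such that
$$E\big(|V|_{y^t}-\nu^K\mu(t)\big)_+\le CN^{-Q}.$$
Put $\Theta(t)=\nu^K\int_0^t\mu$, so that $\Theta(1)\le\nu^K(1+\log N)$.

Let $\psi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For a nonempty closed set $\mathcal F$, put
$$f_t(y)=\psi(\rho(y,\mathcal F)-\Theta(t)).$$
At almost every $y$, the derivative of $\rho(\cdot,\mathcal F)$ along $V$ is at most $|V|_y$ in absolute value. Since $y^t$ has a density, (3.2) gives

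$$
\frac d{dt}Ef_t(y^t)\ge E\big[|\psi'|\,(\nu^K\mu(t)-|V|_{y^t})\big]-\frac{CN^{-Q}}{\sqrt{1-t}}\ge-\frac{CN^{-Q}}{\sqrt{1-t}}.
$$

Integrating in $t$, we obtain
$$P(y^0\in\mathcal F)\le P\big(\rho(y^1,\mathcal F)\le\Theta(1)+1\big)+CN^{-Q}$$
for every closed $\mathcal F$. By Strassen's theorem [Du, §11.6], there is a coupling with $\rho(y^0,y^1)\le\Theta(1)+1$ w.h.p.

Next we remove the smoothing. At $t=0$, the velocity with $V^{\rm loc}=0$ and $v_I=\lambda Z_I=\lambda^2\zeta_I$ is admissible of size $1$. It moves the increments by $\lambda z$. Integrating Lemma 3.2 over $s$ gives $\rho(x,x+\lambda z)\prec1$, both for $x=\xi$ and for $x=g$.

Glue the couplings $(\xi,y^0)$, $(y^0,y^1)$ and $(y^1,g)$. With a larger absolute $K$,
$$\rho(\xi,g)\le\nu^K\quad\text{w.h.p.}\tag{3.5}$$

To recover the iterated sums, use the identity

$$
2\mathbb S_{kl}(y)=S_{kl}(y)^{\otimes2}+\mathcal A_{kl}(y)+\Big[\sum_{u=1}^D\sum_{k<i\le l-u}y_i\wedge y_{i+u}-\sum_{k<i\le l}y_i^{\otimes2}\Big].
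$$

By (3.5) and (2.1), the first two terms differ between $\xi$ and $g$ by at most $\nu^K\sqrt{l-k}$ w.h.p., after enlarging $K$.

The bracket has mean $(l-k)(2\Gamma-\Sigma)+O(m)$ for $y=\xi$, and mean $-(l-k)\Sigma$ for $y=g$. Its fluctuations are $\prec\sqrt{l-k}$. Indeed, for fixed $0\le u\le D$ and $i$ in a fixed residue class modulo $2D$, the products $\xi_i^a\xi_{i+u}^b$ form a rapidly mixing sequence with uniform constants, so (2.1) applies after centering. For $g$ these products are independent. This proves Theorem 2. ∎

## 4. Proof of Theorem 1

### 4.1 A deterministic stability estimate

For vector fields $U_i,u_i$, $1\le i\le n$, put

$$
U_{kl}=\sum_{k<i\le l}U_i,\qquad \mathbb U_{kl}=\sum_{k<i<j\le l}DU_j\,U_i+\sum_{k<i\le l}u_i.
$$

Consider a sequence with
$$|x_k-x_{k-1}-(U_k+u_k)(x_{k-1})|\le\theta^3,$$
and a second such system, marked by bars, with $\bar x_0=x_0$.

**Lemma 4.1.** *There is $c_0=c_0(d)>0$ such that the following holds if $n\theta^2\le c_0$. Suppose that for all $k<l$, with $h=\theta\sqrt{l-k}$ and norms in $C^3$,*

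$$
\|U_{kl}\|,\|\bar U_{kl}\|\le h,\qquad \|\mathbb U_{kl}\|,\|\bar{\mathbb U}_{kl}\|\le h^2,\qquad \|U_{kl}-\bar U_{kl}\|\le\theta,\qquad \|\mathbb U_{kl}-\bar{\mathbb U}_{kl}\|\le\theta h.\tag{4.1}
$$

*Then $\Delta:=\max_k|x_k-\bar x_k|\le C\theta\log(2n)$.*

*Proof.* Put $R_{kl}=x_l-x_k-(U_{kl}+\mathbb U_{kl})(x_k)$. For $k<j<l$ we have $\mathbb U_{kl}=\mathbb U_{kj}+\mathbb U_{jl}+DU_{jl}U_{kj}$. With $e=x_j-x_k$, Taylor's formula therefore gives

$$
\begin{aligned}
R_{kl}-R_{kj}-R_{jl}={}&DU_{jl}(x_k)\big(\mathbb U_{kj}(x_k)+R_{kj}\big)\\
&+\int_0^1\Big((1-s)D^2U_{jl}(x_k+se)[e,e]+D\mathbb U_{jl}(x_k+se)e\Big)ds.
\end{aligned}\tag{4.2}
$$

For $0\le i\le\lceil\log_2n\rceil$ let $h_i=\theta2^{i/2}$. Let $\alpha_i$ and $\beta_i$ be the maxima of $|R_{kl}|$ and $|R_{kl}-\bar R_{kl}|$ over $l-k\le2^i$.

We have $\alpha_0\le h_0^3$. As long as $\alpha_i\le h_i^2$, (4.2) gives $\alpha_{i+1}\le2\alpha_i+Ch_i^3$. Since $2<2^{3/2}$, induction gives $\alpha_i\le Ch_i^3\le h_i^2$ for small $c_0$. The same holds for the second system.

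For $j-k\le2^i$ we thus have $|e|,|\bar e|\le Ch_i$ and $|e-\bar e|\le C(\theta+h_i\Delta)+\beta_i$. Subtracting the two versions of (4.2) gives

$$
\beta_{i+1}\le(2+Ch_i)\beta_i+Ch_i^2(\theta+h_i\Delta),\qquad\beta_0\le2\theta h_0^2.
$$

Divide by $h_{i+1}^2=2h_i^2$ and use $\sum h_i\le C$. This yields $\beta_i\le Ch_i^2((i+1)\theta+\Delta)$. Taking $k=0$ in the definition of $R_{kl}$, we get
$$\Delta\le C\theta+Cc_0(\theta\log(2n)+\Delta).$$
The claim follows for small $c_0$. ∎

### 4.2 Reduction to few dimensions

Translate so that $x_0=0$. Let $N=\lceil T/\varepsilon^2\rceil$, and take $\gamma$ small.

The functions $\mathcal C_k(x,x')=E[B_0(x)\otimes B_k(x')]$ decay superpolynomially in supremum norm by (M), and are bounded in every $C^s$. By interpolation they decay superpolynomially in every $C^s$. Hence $A$ and $c$ have bounded derivatives of all orders, and $\sqrt A$ is Lipschitz [SV, §5.2].

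Let $Y$ be the Euler scheme for $\Xi$ with step $\varepsilon^2$. The classical strong error estimate gives
$$\sup_{t\le T}|Y_{\lfloor t/\varepsilon^2\rfloor}-\Xi(t)|\prec\varepsilon.\tag{4.3}$$

Put $\varrho=\nu^{1/(3d)}$ and $\mathcal Q=[-\varrho,\varrho]^d$. Fix a smooth cutoff $0\le\chi\le1$ that equals $1$ on $[-1,1]^d$ and is supported in $(-2,2)^d$. For a vector field $f$, let $f^{\rm per}$ be the $4\varrho$-periodization of $\chi(\cdot/\varrho)f$. Let $\pi f$ be its Fourier sum over the modes $k\in\mathbb Z^d$ with $|k|_\infty\le\varrho^2$.

The range $\mathcal E$ of $\pi$ has dimension $m\le\nu$. Give it the normalized $L^2$ norm. Then
$$|\pi f|_{\mathcal E}\le\|f\|_\infty,\qquad \|e\|_{C^4}\le C\nu^2|e|_{\mathcal E}\quad(e\in\mathcal E).$$
The $k$-th Fourier coefficient of $f^{\rm per}$ is at most $C(|k|/\varrho)^{-s}\|f\|_{C^s}$. So for every $q$ there is $s$ with
$$\|\pi f-f^{\rm per}\|_{C^4}\le C\varrho^{-q}\|f\|_{C^s}.\tag{4.4}$$

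Apply Theorem 2 to $\xi_k=\pi B_k\in\mathcal E$. On an extension of the probability space we obtain i.i.d. Gaussian vector fields $g_k\in\mathcal E$. Put

$$
A^\circ(x)=E\,g_1(x)^{\otimes2},\qquad c^\circ=E\pi b_0+\sum_{k\ge1}E[D\xi_k\,\xi_0].
$$

The covariance functions of the $\xi_k$ arise from the $\mathcal C_k$ by the same truncation in dimension $2d$. Thus (4.4) gives, for large $N$,

$$
|\pi B_k-B_k|,\ |\pi b_k-b_k|,\ |A^\circ-A|,\ |c^\circ-c|\le\varepsilon^2\quad\text{on }\mathcal Q,\tag{4.5}
$$
$$
E|g_1(x)|^2+E|Dg_1(x)|^2+|c^\circ(x)|+|Dc^\circ(x)|\le C\quad\text{on }\mathbb R^d.\tag{4.6}
$$

### 4.3 Comparison with a Gaussian flow

Take
$$U_k=\varepsilon\pi B_k,\qquad u_k=\varepsilon^2\pi b_k,\qquad \bar U_k=\varepsilon g_k,\qquad \bar u_k=\varepsilon^2c^\circ.$$
We claim that (4.1) holds w.h.p. for all $0\le k<l\le N$, with $\theta=\varepsilon\nu^K$.

The linear map $e\otimes e'\mapsto De'\,e$, from $\mathcal E\otimes\mathcal E$ to $C^3$, has norm at most $C\nu^5$. It sends $\Gamma$ to $c^\circ-E\pi b_0$. So the bounds on the differences follow from Theorem 2 and from (2.1) applied to $\pi b_k-E\pi b_0$. The other bounds then follow from $S_{kl}(g)\prec\sqrt{l-k}$ and $\mathbb S_{kl}(g)\prec l-k$.

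Let $\Phi_{kl}$ be the flow from time $k$ to time $l$ of the maps $x\mapsto x+\varepsilon g_i(x)+\varepsilon^2c^\circ(x)$. By (4.6) and the Burkholder and Gronwall inequalities,

$$
\|\Phi_{kl}(x)-\Phi_{kl}(x')\|_p\le C|x-x'|,\qquad\big\|\max_l|\Phi_{0l}(0)|\big\|_p\le C
$$

for every $p$. Apply Kolmogorov's continuity criterion on balls of radius $2$ and take a union bound. W.h.p.,

$$
|\Phi_{kl}(x)-\Phi_{kl}(x')|\le\nu|x-x'|^{1-\gamma}\quad\text{for all }k\le l\le N,\ |x|\le N,\ |x-x'|\le1.\tag{4.7}
$$

Let $x_k=X_k$ up to and including the first exit from $\mathcal Q$. Afterwards let $x_k=x_{k-1}+(U_k+u_k)(x_{k-1})$. By (4.5), the one-step errors of $x$ are at most $\theta^3$. Also $|x_k|\le C\varepsilon N\le N$.

Given $l\le N$, choose $0=k_0<\dots<k_J=l$ with gaps at most $c_0\theta^{-2}$ and $J\le C\nu^{2K}$. Then

$$
x_l-\Phi_{0l}(0)=\sum_{j=1}^J\Big[\Phi_{k_jl}(x_{k_j})-\Phi_{k_jl}\big(\Phi_{k_{j-1}k_j}(x_{k_{j-1}})\big)\Big].
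$$

By Lemma 4.1 and (4.7), each summand is at most $\nu(C\theta\log N)^{1-\gamma}$. Since $\varepsilon^{-\gamma}\le C\nu$, we get, with a new absolute $K$,
$$\max_l|x_l-\Phi_{0l}(0)|\le\varepsilon\nu^K\quad\text{w.h.p.}$$
Also $\max_l|\Phi_{0l}(0)|\le\varrho/2$ w.h.p. On these events $x$ never leaves $\mathcal Q$, so $x=X$.

The chain $\Phi_{0l}(0)$ has the same law as the Euler scheme $Y^\circ$ with coefficients $\sqrt{A^\circ}$ and $c^\circ$. Drive $Y^\circ$ and $Y$ by the same Brownian motion. On $\mathcal Q$ we have
$$|\sqrt{A^\circ}-\sqrt A|\le C|A^\circ-A|^{1/2}\le C\varepsilon.$$
The Burkholder and Gronwall inequalities therefore bound $\max_l|Y_l^\circ-Y_l|$ by $C\varepsilon$ in every $L^p$, up to the exit of $Y^\circ$ from $\mathcal Q$. W.h.p. there is no exit.

Gluing the couplings and using (4.3), we obtain
$$\sup_{t\le T}|X^\varepsilon(t)-\Xi(t)|\le\varepsilon\nu^K\quad\text{w.h.p.}$$
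Since $K$ is absolute, a small enough $\gamma$ gives the first assertion of Theorem 1. The second follows by taking $Q$ large, because $|X^\varepsilon|\le C/\varepsilon$ and $\sup|\Xi|$ has all moments. ∎

## 5. Proof of Theorem 3

The coupling of Theorem 1 anticipates the future, so it cannot be used to transfer stopping times. We use it instead to compare conditional expectations, at all dyadic scales.

### 5.1 Reduction to two chains

First restrict the game for $\Xi$ to grid times. Let $\sigma^+$ denote $\sigma$ rounded up to the grid. Let $\mathrm{osc}$ be the largest oscillation of the finite payoffs over a time $\varepsilon^2$, so that $\mathrm{osc}\prec\varepsilon$. Since $F\le G$,

* $\mathcal R(\sigma^+,\tau)\le\mathcal R(\sigma,\tau)+\mathrm{osc}$ when $\tau$ is on the grid;
* $\mathcal R(\sigma,\tau)\le\mathcal R(\sigma,\tau^+)+\mathrm{osc}$ when $\sigma$ is on the grid.

So the restriction changes the value by at most $E\,\mathrm{osc}$. By (4.3), replacing $\Xi$ by its Euler scheme $Y$ costs at most $C\varepsilon\nu^K$. Truncating the payoffs at $\pm N$ costs $O(1/N)$, because their maxima have bounded second moments along both $X$ and $Y$. (If $G\equiv\infty$, it becomes $G\equiv N$, and the minimizer still never gains by stopping.)

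Let $P$ and $\tilde P$ be the laws of the chains $X$ and $Y$, in either order. A *history* at time $k$ is $\omega=(\omega_0,\dots,\omega_k)$, with the supremum distance. Write $P_k,E_k$ and $\tilde P_k,\tilde E_k$ for the law and expectation of its continuation. These are defined for every history.

Both chains are generated by i.i.d. random maps. With $\eta=\varepsilon\nu$, the following hold uniformly in the histories.

* **(C1)** The $P$- and $\tilde P$-continuations of a history can be coupled to stay within $\eta$ of each other w.h.p. This follows from Theorem 1 and (4.3), used with smaller exponents.
* **(C2)** Continuations of $\omega$ and $\omega'$ by the same maps are at distance at most $C|\omega-\omega'|$ in every $L^p$, by the Burkholder and Gronwall inequalities. Hence their distance is at most $\nu|\omega-\omega'|$ w.h.p.
* **(C3)** A single step is $O(\varepsilon)$ in every $L^p$, and hence at most $\eta$ w.h.p.

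### 5.2 Transfer of a stopped martingale

**Lemma 5.1.** *Let $H_k$ and $e_k$ be $\Lambda$-Lipschitz functions of the history, with $\Lambda\ge1$, $|H|\le N$, $e\ge0$ and $e_N=0$. Suppose that*
$$|H_k-\tilde E_kH_{k+1}|\le N^{-4}\quad\text{wherever }e_k>0.$$
*Put $\beta=2\Lambda\nu\eta$. Start from any history at any time $k_0$, and let $\tau$ be the first $k\ge k_0$ with $e_k\le\beta$. Then*
$$|E_{k_0}H_\tau-H_{k_0}|\le C\beta\log N.$$

*Proof.* Relabel $k_0$ as $0$. By freezing the paths, $H$ and $e$ after the terminal time, assume the horizon is a power of two, $\bar N\le2N$.

For each dyadic interval $I=(s,t]$ that is the left half of its parent $(s,t']$, singletons included, put
$$f_I=H_t-\tilde E_tH_{t'}.$$
For $I=(0,\bar N]$ put $t'=t$ and $f_I=H_{\bar N}$. Sums over $I$ below run over these intervals.

Telescoping along the dyadic intervals containing $k+1$ gives
$$H_{k+1}=\sum_{I\ni k+1}\tilde E_{k+1}f_I.$$
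Write $\tilde M_k^I=\tilde E_kf_I$ and $M_k^I=E_kf_I$. Summing $H_{k+1}-\tilde E_kH_{k+1}$ over $k<\tau$, we find on every path

$$
H_\tau-H_0=\sum_I1_{\tau>s}\big(\tilde M^I_{\tau\wedge t}-\tilde M_s^I\big)+O(N^{-3}).\tag{5.1}
$$

The same sum with $M^I$ in place of $\tilde M^I$ has $P$-expectation zero.

Let $\mathcal E_I=\{\min_{t\le j\le t'}e_j\le\beta\}$. We claim that histories at time $t$ with $|\omega-\omega'|\le\eta$ satisfy
$$|f_I(\omega)-f_I(\omega')|\le\beta P_t(\mathcal E_I)(\omega)+C\beta N^{-2}.\tag{5.2}$$
For $I=(0,\bar N]$ this is clear, since $\mathcal E_I$ is certain.

For the other intervals, continue both histories by the same $\tilde P$-maps. Let $\rho$ be the first $j\ge t$ at which $e_j=0$ on either path, capped at $t'$. By optional stopping, for each of the two paths,
$$f_I=\tilde E_t[(H_\rho-H_{t'})1_{\rho<t'}]+O(N^{-3}).$$
By (C2), the paths stay within $\nu\eta$ of each other w.h.p. On that event the two integrands differ by at most $\beta1_{\rho<t'}$. Moreover, $\rho<t'$ then forces $\min_{[t,t']}e\le\beta/2$ on the continuation of $\omega$. By (C1), this last event has probability at most $P_t(\mathcal E_I)(\omega)+CN^{-Q}$. This proves (5.2).

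Applying (C1) from a time $k\le t$, and then (5.2), gives
$$|M_k^I-\tilde M_k^I|\le\beta P_k(\mathcal E_I)+C\beta N^{-2}.$$
Insert this in (5.1) and apply optional stopping to the martingale $P_k(\mathcal E_I)$. We obtain
$$|E_0H_\tau-H_0|\le2\beta\sum_IP_0(\tau>s,\ \mathcal E_I)+C\beta.$$
On $\mathcal E_I$ we have $\tau\le t'$. The parents $(s,t']$ of a given level are disjoint, so each level contributes at most $1$ to the sum. ∎

### 5.3 Penalization

The value function of the game under $P$ satisfies the usual backward recursion

$$
U_N=F_N,\qquad U_k=\min\big(G_k,\max(F_k,E_kU_{k+1})\big).
$$

By (C2), using the same stopping times for two histories, $U_k$ is $C$-Lipschitz. Also $F\le U\le G$, and
$$U_k\le E_kU_{k+1}\quad\text{wherever }U_k>F_k.\tag{5.3}$$

Lemma 5.1 requires a martingale, whereas (5.3) is only an inequality. We therefore introduce an auxiliary stopping problem. Put $a=\nu^4\eta$ and

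$$
\Psi_k=\max_{j<k}e^{-(U_j-F_j)/a}\quad(\Psi_0=0),\qquad J_k^\lambda=\inf_{k\le\sigma\le N}\tilde E_k[U_\sigma+\lambda\Psi_\sigma].
$$

Let $H^\lambda=\min(U,J^\lambda)$. Let $\Delta(\lambda)\le2N$ be the supremum of $U-H^\lambda$ over all times and histories. Put $j_0=\lceil2/\gamma\rceil$.

**Lemma 5.2.** *For $2N\le\lambda\le2^{j_0}N$ and large $N$,*
$$\Delta(\lambda)\le\nu^2\eta+\nu^{-1}\Delta(\lambda/2).$$

*Proof.* Write $J=J^\lambda$ and $H=H^\lambda$.

*Step 1: $H_k$ is $\Lambda$-Lipschitz, with $\Lambda=C(1+\nu\Delta(\lambda/2)/a)$.* Let $r=|\omega-\omega'|$. If $J_k(\omega)\ge U_k(\omega)$, then
$$H_k(\omega')\le U_k(\omega')\le H_k(\omega)+Cr.$$

Otherwise let $\sigma$ be optimal for $J_k(\omega)$. At $\omega$ we have

$$
\tilde E_k[U_\sigma+\lambda\Psi_\sigma]<U_k,\qquad\tilde E_k[U_\sigma+\tfrac\lambda2\Psi_\sigma]\ge U_k-\Delta(\lambda/2).
$$

Subtracting gives $\lambda\tilde E_k\Psi_\sigma\le2\Delta(\lambda/2)$.

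Use the same maps and the same $\sigma$ from $\omega'$, and let $Z$ be the distance between the two paths. Since $\min_{j<\sigma}(U_j-F_j)$ is nonnegative and $C$-Lipschitz in the path, Taylor's formula gives
$$\Psi'_\sigma\le\Psi_\sigma+C\Psi_\sigma Z/a+CZ^2/a^2.$$
By (C2), $\tilde E_k[\Psi_\sigma Z]\le\nu r\,\tilde E_k\Psi_\sigma+CrN^{-Q}$. In both cases, therefore,
$$H_k(\omega')\le H_k(\omega)+\Lambda r+C\lambda r^2/a^2.$$
Subdividing the segment from $\omega$ to $\omega'$ removes the quadratic term. We take $\Lambda$ at least $1$ and at least the Lipschitz constant of $U$.

*Step 2: the martingale property.* Suppose $H_k<U_k$ at $\omega$. Then $k<N$ and stopping at once is not optimal, so
$$H_k=J_k=\tilde E_kJ_{k+1}\ge\tilde E_kH_{k+1}.$$
Moreover $U_k>F_k$. Otherwise $\Psi_\sigma=1$ for $\sigma>k$, and $\lambda\ge2N$ would give $J_k\ge U_k$. So (5.3) applies.

Let $\omega^+$ extend $\omega$ by a step of length zero. By (C3),
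$$U_{k+1}(\omega^+)\ge U_k(\omega)-C\varepsilon,\qquad H_{k+1}(\omega^+)\le H_k(\omega)+C\Lambda\varepsilon.$$
Suppose further that $U_k-H_k>C_1\Lambda\eta$, with $C_1$ a large constant. Then after any step of length at most $\eta$ we still have $H_{k+1}<U_{k+1}$, and hence $H_{k+1}=J_{k+1}$. Since $|J|\le CN$, (C3) gives $|H_k-\tilde E_kH_{k+1}|\le N^{-4}$.

*Step 3: transfer to $P$.* Apply Lemma 5.1 with $e=(U-H-C_1\Lambda\eta)_+$ and Lipschitz constant $2\Lambda$, starting from any history at any time $k$. At $\tau$ we have $H_\tau\ge U_\tau-C\Lambda\nu\eta$. Before $\tau$, $U$ is a $P$-submartingale by Step 2. Hence

$$
H_k\ge E_kU_\tau-C\Lambda\nu\eta\log N\ge U_k-C\Lambda\nu\eta\log N.
$$

Substituting the values of $\Lambda$ and $a$ proves the lemma. ∎

Take $\lambda=2^{j_0}N$ and apply Lemma 5.2 $j_0$ times. This gives
$$\Delta(\lambda)\le2\nu^2\eta+2N\nu^{-j_0}\le3\nu^2\eta.$$

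In the game under $\tilde P$, let the maximizer use
$$\tau^*=\min\{k:U_k-F_k\le\nu a\}.$$
For every stopping time $\sigma$ we have $\Psi_{\sigma\wedge\tau^*}\le e^{-\nu}$ and $\mathcal R(\sigma,\tau^*)\ge U_{\sigma\wedge\tau^*}-\nu a$. Therefore

$$
\tilde E_0\mathcal R(\sigma,\tau^*)\ge J_0^\lambda-\lambda e^{-\nu}-\nu a\ge U_0-C\nu^6\varepsilon.
$$

So the value under $\tilde P$ is at least the value under $P$ minus $C\nu^6\varepsilon$. Exchanging $P$ and $\tilde P$ gives the reverse inequality. Together with §5.1 and a small enough choice of $\gamma$, this proves Theorem 3. ∎
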